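\documentclass[a4paper,10pt]{article}
\usepackage[a4paper,left=3.0cm,right=3.0cm,top=3.5cm,bottom=3.0cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Wright's conjecture holds for every distribution of delays}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The logistic equation with a distributed delay is a basic nonlinear model of delayed negative feedback. Its positive steady state is known to be linearly stable, whatever the shape of the distribution, when the growth rate $r$ and the mean delay $E$ satisfy $rE<\pi/2$. Linear stability does not exclude large sustained oscillations. For a single discrete delay, their absence is the conjecture of Wright, which was settled after sixty years by computer-assisted methods. We prove that if $rE\le\pi/2$, the steady state is globally asymptotically stable for every distribution of delays, with bounded or unbounded support. The constant is optimal, and the proof needs no computer. Thus, if the equation with a discrete delay is globally stable, it remains so when the delay is spread in any way about the same mean.
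\end{abstract}

\section{Introduction}
The delayed logistic equation
\begin{equation}\label{eq:log}
\dot N(t)=rN(t)\Bigl(1-\frac1{N^*}\int_0^\infty N(t-\tau)\,d\eta(\tau)\Bigr)
\end{equation}
describes a population whose growth is inhibited by its own past \cite{hutchinson,cushing,gopalsamy,kuang}. The constant $r>0$ is the growth rate and $N^*>0$ is the steady state. The distribution of delays $\eta$ is a probability measure on $[0,\infty)$. It may have atoms, including one at $0$, and we only assume that its mean
\[
E=\int_0^\infty\tau\,d\eta(\tau)
\]
is finite. Measuring $N$ in units of $N^*$ and time in units of $1/r$ replaces $E$ by $rE$ and gives
\begin{equation}\label{eq:N}
\dot N=N(1-P),\qquad P(t)=\int_0^\infty N(t-\tau)\,d\eta(\tau).
\end{equation}
An initial history is a bounded, continuous, nonnegative function on $(-\infty,0]$ with $N(0)>0$. The steady state is \emph{stable} if for each $\varepsilon>0$ there is $\delta>0$ such that $\sup_{t\le0}|N(t)-1|<\delta$ implies $|N(t)-1|<\varepsilon$ for all $t\ge0$. We call $\eta$ \emph{globally stable} if the steady state is stable and $N(t)\to1$ for every initial history.

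For a single discrete delay, equation (\ref{eq:N}) is Wright's equation, and the answer is known.

\begin{theorem}[\cite{wright,bckn,vdbj}]\label{th:wright}
Let $\eta$ be the Dirac mass at $E$. All solutions of equation (\ref{eq:N}) converge to $1$ if and only if
\begin{equation}\label{eq:sc}
E\le\frac\pi2 .
\end{equation}
\end{theorem}

Wright \cite{wright} proved necessity in 1955, together with sufficiency for $E\le3/2$. Sufficiency up to $\pi/2$ became known as Wright's conjecture. B\'anhelyi, Csendes, Krisztin and Neumaier \cite{bckn} reached $E\le1.5706$, and van den Berg and Jaquette \cite{vdbj} closed the remaining gap. Both proofs are computer-assisted. Both also rest on a reduction to slowly oscillating periodic solutions, which is not available for a general distribution. For a discrete delay and other feedback functions with negative Schwarzian derivative, the bound $37/24$ was obtained in \cite{diaz}.

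For distributed delays, the optimal results concern the linearized equation. Krisztin \cite{krisztin1990} showed that $E<\pi/2$ implies linear stability for equation (\ref{eq:N}). Bernard \cite{bernard} and Bernard and Crauste \cite{bc} proved the general principle for scalar linear equations, with an instantaneous term: among distributions with a given mean and an exponential tail, the Dirac mass is the least stable. The global results that we know of are weaker. The $3/2$ theorems apply to equation (\ref{eq:N}), but with the largest delay in place of the mean \cite{kuang,ltt}. They give nothing for a gamma distribution, for instance. Conditions on the mean delay exist for nonlinear and nonautonomous equations \cite{krisztin1991,gopalsamy,kuang}, but they stop short of the linear threshold.

We show that the principle of \cite{bernard} holds globally for the logistic equation: \emph{every distribution whose mean satisfies inequality (\ref{eq:sc}) is globally stable} (Theorem \ref{th:main}). Just beyond the threshold, all sustained oscillations have amplitude $O(\sqrt{E-\pi/2})$, uniformly in the distribution. The proof uses neither Theorem \ref{th:wright} nor the linear theory, so it contains a new proof of Wright's conjecture. Its numerical part consists of a few values of elementary functions.

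Section \ref{s:pre} contains an estimate for a single excursion from the steady state, and rough bounds on the solutions. Section \ref{s:speed} bounds the speed of an oscillation in terms of its amplitude. The two estimates are combined in section \ref{s:g} to prove global stability. Examples are discussed in section \ref{s:b}.

\section{Preliminary results}\label{s:pre}
By the usual contraction argument, each initial history determines a unique solution. It satisfies $0<N(t)\le N(0)e^t$, so it exists for all $t\ge0$. The first lemma is standard.

\begin{lem}\label{l:pers}
Every solution of equation (\ref{eq:N}) is bounded, and bounded away from zero, on $[0,\infty)$.
\end{lem}

\begin{proof}
Choose $T$ with $\eta([0,T])\ge1/2$. Since $\dot N\le N$, we have $P(t)\ge e^{-T}N(t)/2$ for $t\ge T$. Thus $N$ decreases whenever it exceeds $2e^T$, and $N\le K$ on $\mathbb R$ for some $K$. Enlarge $T$ so that $K\eta((T,\infty))\le1/2$. Since $\dot N\ge-KN$, we have $P(t)\le e^{KT}N(t)+1/2$ for $t\ge T$. Thus $N$ increases whenever it is below $e^{-KT}/2$.
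\end{proof}

An \emph{entire solution} is a solution of equation (\ref{eq:N}) on all of $\mathbb R$ with $0<\inf N\le\sup N<\infty$. If $N$ is any solution and $t_n\to\infty$, then a subsequence of the translates $N(t_n+\cdot)$ converges locally uniformly to an entire solution. This follows from Lemma \ref{l:pers}, the Arzel\`a--Ascoli theorem and dominated convergence. Our task is to show that under inequality (\ref{eq:sc}), the only entire solution is $N\equiv1$.

The \emph{hull} of an entire solution is the closure of the set of its translates for locally uniform convergence. It is compact, invariant under translation, and made of entire solutions with values in $[\inf N,\sup N]$. Any continuous function of $(N(0),P(0))$ attains its maximum on the hull.

For an entire solution, $\dot N$ is bounded and we may differentiate $P$ under the integral. This gives a second logistic equation,
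\begin{equation}\label{eq:P}
\dot P=P(1-Q),\qquad P(t)Q(t)=\int_0^\infty N(t-\tau)P(t-\tau)\,d\eta(\tau).
\end{equation}
Since $P$ is an average of values of $N$, and $Q$ is an average of values of $P$, both take their values in $[\inf N,\sup N]$.

Following Wright \cite{wright}, we estimate an excursion by integrating the equation from the last crossing of the steady state. With a distribution, there is a difficulty: mass placed at short delays leaves room for longer delays at the same mean. Short delays, however, already sense the current excursion and oppose it. The function $h$ below accounts for this effect.

\begin{prop}\label{pr:exc}
Let $N$ be an entire solution with $N(t_1)\ne1$. Let $\sigma=\pm1$ be the sign of $N(t_1)-1$, and let $y=\sigma(N-1)$. There is a last time $t_0<t_1$ with $N(t_0)=1$. Suppose that $Y$ is a constant, that $g$ and $h$ are continuous nonincreasing functions on $[0,\infty)$ with $0\le g\le Y$ and $h\ge0$, and that
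\begin{equation}\label{eq:gh}
-y(t_0-s)\le Y-g(s)\quad(s\ge0),\qquad y(t_1-s)\ge h(s)\quad(0\le s\le t_1-t_0).
\end{equation}
Then
\[
|\log N(t_1)|\le EY-\inf_{\tau\ge0}J(\tau),\qquad\text{where}\quad J(\tau)=\int_0^\tau g(s)\,ds+\int_\tau^\infty h(s)\,ds .
\]
\end{prop}

\begin{proof}
We have $\frac d{dt}\,\sigma\log N(t)=-\int y(t-\tau)\,d\eta(\tau)$. If $y$ were positive on $(-\infty,t_1]$, it would be decreasing there. The derivative of $\sigma\log N$ would then be at most $-y(t_1)$ on this half-line, and $\log N$ would be unbounded. Hence $t_0$ exists. Integrating from $t_0$ to $t_1$,
\[
|\log N(t_1)|=\int_0^\infty\Gamma(\tau)\,d\eta(\tau),\qquad\Gamma(\tau)=-\int_{t_0-\tau}^{t_1-\tau}y(t)\,dt .
\]
Let $L=t_1-t_0$. Since $y(t_0)=0$, the function $h$ vanishes on $[L,\infty)$. Moreover,
\[
\Gamma(\tau)=\begin{cases}
-\int_0^\tau y(t_0-s)\,ds-\int_\tau^Ly(t_1-s)\,ds,&\tau\le L,\\[1mm]
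-\int_{\tau-L}^\tau y(t_0-s)\,ds,&\tau>L.
\end{cases}
\]
In both cases, (\ref{eq:gh}) and $Y-g\ge0$ give $\Gamma(\tau)\le Y\tau-J(\tau)$. It remains to integrate against $\eta$.
\end{proof}

We first use this estimate to confine entire solutions to a fixed interval. Note that $\pi/2<1.575$.

\begin{lem}\label{l:box}
If $E\le1.575$, every entire solution satisfies $2/7\le N\le2$.
\end{lem}

\begin{proof}
\emph{Upper bound from a lower bound.} Suppose that $N\ge1-V$, with $0<V\le1$. Passing to the hull, assume that $N(0)=\sup N$, so that $P(0)=1$. Equation (\ref{eq:P}) gives $\dot P\le VP$, hence $P(-s)\ge e^{-Vs}$ for $s\ge0$. Equation (\ref{eq:N}) then gives
\[
N(-\tau)\ge N(0)G(\tau),\qquad G(\tau)=\exp\Bigl(-\tau+\frac{1-e^{-V\tau}}V\Bigr).
\]
If $G(\tau)\ge1-\tau/T$ for all $\tau\ge0$ and some $T>E$, then $1=P(0)\ge N(0)(1-E/T)$, that is,
\begin{equation}\label{eq:up}
\sup N\le\frac T{T-E}.
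\end{equation}
With $u=e^{-V\tau}$, we have $G'=-(1-u)G$ and $G''=\bigl((1-u)^2-Vu\bigr)G$. So $G$ is first concave and then convex. Suppose that the tangent at a point $\tau_0$ of the convex part is at least $1$ at $\tau=0$, and vanishes beyond $T$. Since $G>0$, we get $G(\tau)\ge1-\tau/T$ on the convex part. The inequality then holds at both ends of the concave part, hence on all of it. This justifies the following two values of $T$.
\[
\begin{array}{c|c|c|c|c}
V&\tau_0&\text{tangent at }\tau=0&\text{zero of the tangent}&T\\\hline
1&1.6&1.021\ldots&2.852\ldots&2.85\\
0.78&1.85&1.010\ldots&3.159\ldots&3.15
\end{array}
\]

\emph{Lower bound from an upper bound.} Suppose that $N\le K$, with $K>1$, and that $\inf N=e^{-m}$ with $e^m>K$. Passing to the hull, assume that $N(t_1)=e^{-m}$. Let $Y=K-1$. Since $\dot N\ge-YN$, Proposition \ref{pr:exc} applies with
\[
g(s)=(K-e^{Ys})_+,\qquad h(s)=(1-e^{Ys-m})_+ .
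\]
The derivative $J'=g-h$ is decreasing while $e^{Ys}\le K$, and nonpositive afterwards. So the infimum of $J$ is $J(0)$ or $J(\infty)$, and
\begin{equation}\label{eq:low}
m\le E(K-1)-\frac{\min\{K\log K-K+1,\ m-1+e^{-m}\}}{K-1}.
\end{equation}

\emph{Iteration.} Inequality (\ref{eq:up}) with $V=1$ gives $N\le9/4$. If $m>1.51$, inequality (\ref{eq:low}) with $K=9/4$ gives $m\le1.96875-0.459<1.51$, a contradiction. Therefore $N\ge e^{-1.51}>0.22$. Now inequality (\ref{eq:up}) with $V=0.78$ gives $N\le2$. If $m>1.25$, inequality (\ref{eq:low}) with $K=2$ gives $m\le1.575-0.386<1.25$, again a contradiction. Therefore $N\ge e^{-1.25}>2/7$.
\end{proof}

\section{Speed of the oscillations}\label{s:speed}
To reach the constant $\pi/2$, the functions $g$ and $h$ must be nearly exact for small oscillations. They will come from a sharp bound on the speed of $N$. The linear prototype is the Bernstein--Szeg\H o inequality $x^2+\dot x^2\le\sup x^2$ for bounded real functions of exponential type $1$ \cite{ds}. Phase plane comparisons for delay equations go back to Kaplan and Yorke \cite{ky}. The comparison made here uses only the fact that $(P,\dot P)$ is an average of past values of $(N,\dot N)$, and it is therefore insensitive to the shape of $\eta$.

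Let $N\not\equiv1$ be an entire solution with $2/7\le N\le2$. We use the coordinates
\[
a=\frac{N-1}{N+4},\qquad b=\frac{P-1}{P+4},\qquad c=\frac{Q-1}{Q+4},
\]
and we set
\[
\rho=\sup_{t}|a(t)|\in(0,1/6],\qquad\omega=1+2\rho^2 .
\]
The number $4$ is chosen so that the small periodic solutions of Wright's equation have opposite extreme values of $a$, up to third order in the amplitude. On the whole hull, $|a|$, $|b|$ and $|c|$ are at most $\rho$. Since $N=(1+4a)/(1-a)$ and $N-1=5a/(1-a)$, equations (\ref{eq:N}) and (\ref{eq:P}) become
\begin{equation}\label{eq:abc}
\dot a=-(1-a)(1+4a)\frac b{1-b},\qquad\dot b=-(1-b)(1+4b)\frac c{1-c}.
\end{equation}
We also define
\[
D(x)=(1-x)^2(1+4x)=1+2x-7x^2+4x^3 .
\]
This polynomial is increasing on $[-1/6,1/6]$, with $D(-1/6)=49/108$ and $D(0)=1$.

\begin{lem}\label{l:alg}
If $|a|\le\rho$ and $|b|\le\rho$, then
\[
(1-a)\bigl(\omega\sqrt{1+4b}+\omega^2a+2b^2\bigr)\ge D(b).
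\]
\end{lem}

\begin{proof}
Let $\Delta$ be the left side minus the right side. Put $\varepsilon=2\rho^2$, $A=\omega a$, $q=\sqrt{1+4b}$ and $z=q-1$. Using $2b=z+z^2/2$, we find
\[
\Delta=\varepsilon(1+A)-A^2+z(\varepsilon-A)-\frac{z^2}2+b^2(9-2a-4b).
\]
Since $4b=z(1+q)=q^2-1$ and $2a\le1/3$, the last term is at least $z^2(1+q)^2(29/3-q^2)/16$. The coefficient of $z^2$ here increases with $q$ for $1/3\le q^2\le5/3$, and exceeds $1.45$ at $q^2=1/3$. Hence
\[
\Delta\ge\varepsilon(1+A)-A^2+z(\varepsilon-A)+0.95z^2\ge\varepsilon(1+A)-A^2-\frac{(\varepsilon-A)^2}{3.8}.
\]
Finally, $|A|\le\frac{19}{18}\rho\le\frac{19}{108}$ and $|\varepsilon-A|\le\frac{25}{18}\rho$, so $\Delta\ge(1.648-1.115-0.508)\rho^2>0$.
\end{proof}

\begin{theorem}\label{th:speed}
Every solution in the hull of $N$ satisfies, at all times,
\begin{equation}\label{eq:speed}
(1+4a)\,b^2\le\omega^2(\rho^2-a^2).
\end{equation}
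\end{theorem}

\begin{proof}
Let $H(a,b)=\omega^2a^2+(1+4a)b^2$, and let $M$ be its maximum over the hull and over all times. Consider a solution in the hull that attains $M$ at $t=0$. Suppose that $M>\omega^2\rho^2$. Then $b(0)\ne0$. We show that at $t=0$ we have both $H(b,c)\le M$ and $H(b,c)>M$.

For the first inequality, observe that
\[
\frac{H(a,b)-M}{1-a}=\frac{\omega^2(N-1)^2}{5(N+4)}+N\psi(P)-M\,\frac{N+4}5,\qquad\psi(P)=\Bigl(\frac{P-1}{P+4}\Bigr)^2 .
\]
The function $\psi$ is convex for $0<P\le7/2$, so its perspective $N\psi(P)$ is a convex function of the pair $(N,NP)$. The other two terms are convex in $N$. The right side is thus a convex function of $(N,NP)$, and it is nonpositive at all times. By equations (\ref{eq:N}) and (\ref{eq:P}), the pair $(P,PQ)$ is the average of $(N,NP)$ over the past with respect to $\eta$. Jensen's inequality gives $(H(b,c)-M)/(1-b)\le0$.

For the second inequality, let $w=\omega^2a+2b^2$. The time derivative of $H(a,b)$ vanishes at $t=0$, so $w\dot a+(1+4a)b\dot b=0$. Substituting (\ref{eq:abc}) and dividing by $(1+4a)b$, we obtain
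\[
w(1-a)(1-c)=-cD(b).
\]
Let $W=D(b)-w(1-a)$. The last equation gives
\[
cW=-w(1-a),\qquad(1-c)W=D(b)>0 .
\]
Thus $W>0$, while Lemma \ref{l:alg} says that $W\le\omega(1-a)\sqrt{1+4b}$. It follows that $(1+4b)c^2\ge w^2/\omega^2$, and
\[
H(b,c)\ge\omega^2b^2+\frac{w^2}{\omega^2}=H(a,b)+(\omega^2-1)b^2+\frac{4b^4}{\omega^2}>M .
\]
This contradiction shows that $M\le\omega^2\rho^2$, which is inequality (\ref{eq:speed}).
\end{proof}

\section{Global stability of a general distribution of delays}\label{s:g}
We keep the notation of section \ref{s:speed}. Passing to the hull, we may assume that the amplitude is attained: $a(t_1)=\sigma\rho$, with $\sigma=\pm1$. Let $t_0$ and $y$ be as in Proposition \ref{pr:exc}. Define a phase $\vartheta(t)\in[0,\pi]$ by $a=\sigma\rho\cos\vartheta$. Then $\vartheta(t_1)=0$, $\vartheta(t_0)=\pi/2$, and
\[
y=\frac{5\rho\cos\vartheta}{1-\sigma\rho\cos\vartheta}
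\]
is a decreasing function of $\vartheta$.

Theorem \ref{th:speed} limits the rate at which the phase can decrease. If $0<\vartheta<\pi$ and $\dot\vartheta<0$, then $\sigma b<0$, and (\ref{eq:abc}) and (\ref{eq:speed}) give
\[
\frac1{|\dot\vartheta|}=\frac{\rho\sin\vartheta}{(1-a)(1+4a)}\Bigl(\frac1{|b|}+\sigma\Bigr)\ge\frac1{\omega(1-a)\sqrt{1+4a}}+\frac{\sigma\rho\sin\vartheta}{(1-a)(1+4a)}.
\]
By the inequality of arithmetic and geometric means, $(1-a)^4(1+4a)\le1$. The right side is therefore at least
\begin{equation}\label{eq:ell}
\ell(\vartheta)=(1-a)\Bigl(\frac1\omega+\frac{\sigma\rho\sin\vartheta}{D(a)}\Bigr)>0,\qquad a=\sigma\rho\cos\vartheta .
\end{equation}
Thus $-\ell(\vartheta)\dot\vartheta\le1$ whenever $0<\vartheta<\pi$. In particular, the phase needs a time at least $\int_{\vartheta'}^{\vartheta''}\ell$ to go from a value $\vartheta''$ down to a value $\vartheta'$, whether or not it does so monotonically.

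Let $\ell_0$ and $\ell_1$ be positive continuous functions such that
\begin{equation}\label{eq:l01}
\ell_0(\theta)\le\ell(\pi/2+\theta),\qquad\ell_1(\theta)\le\ell(\theta)\qquad(0\le\theta\le\pi/2).
\end{equation}
For $i=0,1$, let $T_i=\int_0^{\pi/2}\ell_i$. Define $\theta_i(s)$ by $\int_0^{\theta_i(s)}\ell_i=s$ for $s\le T_i$, and by $\theta_i(s)=\pi/2$ for $s\ge T_i$. Then $\vartheta(t_0-s)\le\pi/2+\theta_0(s)$ for $s\ge0$, and $\vartheta(t_1-s)\le\theta_1(s)$ for $0\le s\le t_1-t_0$. Hence the hypotheses of Proposition \ref{pr:exc} hold with
\begin{equation}\label{eq:Ygh}
Y=\frac{5\rho}{1+\sigma\rho},\qquad g=Y\,\frac{1-\sin\theta_0}{1+\sigma\rho\sin\theta_0},\qquad h=\frac{5\rho\cos\theta_1}{1-\sigma\rho\cos\theta_1}.
\end{equation}

\begin{lem}\label{l:J}
The functions $\ell_0$ and $\ell_1$ can be chosen so that, for all $\tau\ge0$,
\[
J(\tau)\ge Y\Bigl(\frac\pi2-1+\frac{\sigma\rho}2-1.77\rho^2\Bigr).
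\]
\end{lem}

\begin{proof}
We write $u=\rho\cos\theta$ and $v=\rho\sin\theta$, and we use the decomposition
\[
J(\tau)=\int_0^\infty g-\int_\tau^\infty(g-h).
\]
The integrals are computed with the substitutions $ds=\ell_i(\theta)\,d\theta$.

\emph{Case $\sigma=-1$.} Let $\mu=1-3\rho^2$, so that $1/\omega\ge\mu+\rho^2$, and take
\[
\ell_0=\ell_1=(1-v)(\mu-u).
\]
At the phase $\pi/2+\theta$ we have $a=v$ and $D(a)\ge1$, which gives the first inequality in (\ref{eq:l01}). At the phase $\theta$ we have $a=-u$. Since $(1+u)(1-4u)(1+10u)\ge1$ for $0\le u\le1/6$,
\[
\ell(\theta)-\ell_1(\theta)\ge\frac{1+u}\omega-v(1+10u)-(1-v)(\mu-u)\ge\rho^2(1-3v)+u\Bigl(1+\frac1\omega-11v\Bigr)\ge0 .
\]
This is the second inequality in (\ref{eq:l01}). Next,
\[
\int_0^\infty g=Y\int_0^{\pi/2}(1-\sin\theta)(\mu-u)\,d\theta=Y\Bigl(\mu\Bigl(\frac\pi2-1\Bigr)-\frac\rho2\Bigr)\ge Y\Bigl(\frac\pi2-1-\frac\rho2-1.72\rho^2\Bigr).
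\]
Since $(1-\rho)(1-v)/(1+u)\ge25/42$, we also have
\[
\int_\tau^\infty(h-g)\ge Y\int_{\theta_0(\tau)}^{\pi/2}k(\theta)(\mu-u)\,d\theta,\qquad k(\theta)=\frac{25}{42}\cos\theta-1+\sin\theta .
\]
The function $k$ is concave, with $k(0)<0$, $k(\pi/2)=0$ and $\int_0^{\pi/2}k=67/42-\pi/2>0$. So it changes sign once, from negative to positive, at some $\theta_*$, and $\int_\theta^{\pi/2}k\ge0$ for every $\theta$. The weight $\mu-u$ is positive and increasing, hence $k(\theta)(\mu-u)\ge k(\theta)(\mu-\rho\cos\theta_*)$. It follows that $\int_\tau^\infty(h-g)\ge0$, which settles this case.

\emph{Case $\sigma=1$.} Take
\[
\omega\ell_0=(1+v)(1+u),\qquad\omega\ell_1=1-u+v(1-3u).
\]
The inequalities (\ref{eq:l01}) follow from $\omega\ge1$, $D(-v)\le1$ and $(1-u)(1+4u)(1-3u)\le1$. We have
\begin{equation}\label{eq:intg}
\int_0^\infty g=\frac Y\omega\int_0^{\pi/2}(1-\sin\theta)(1+u)\,d\theta=\frac Y\omega\Bigl(\frac\pi2-1+\frac\rho2\Bigr)\ge Y\Bigl(\frac\pi2-1+\frac\rho2-1.31\rho^2\Bigr).
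\end{equation}
In this case $g$ vanishes later than $h$, so $\int_\tau^\infty(g-h)$ can be positive. We show that it is small. We may assume that $\tau\le T_0$. Direct computation gives
\[
\omega\ell_1\le1+\rho\le\omega\ell_0,\qquad\omega T_0=\frac\pi2+2\rho+\frac{\rho^2}2,\qquad\omega T_1=\frac\pi2-\frac{3\rho^2}2 .
\]
Let $x_i=\pi/2-\theta_i(\tau)$. Then $(1+\rho)x_0\le\omega(T_0-\tau)$ and $(1+\rho)x_1\ge\omega(T_1-\tau)$. As $\omega(T_0-T_1)=2\rho(1+\rho)$, we get $x_1\ge(x_0-2\rho)_+$. Using $1+u\le1+\rho$ for $g$, and $\omega\ell_1\ge1-u$ for $h$,
\[
\int_\tau^\infty g\le\frac{(1+\rho)Y}\omega(x_0-\sin x_0),\qquad\int_\tau^\infty h\ge\frac{(1+\rho)Y}\omega(1-\cos x_1).
\]
Therefore
\[
\int_\tau^\infty(g-h)\le\frac{(1+\rho)Y}\omega\,\Lambda(x_0),\qquad\Lambda(x)=x-\sin x-1+\cos\bigl((x-2\rho)_+\bigr).
\]

We claim that $\Lambda\le\frac73\rho^3$ on $[0,\pi/2]$. On $[0,2\rho]$ we have $\Lambda(x)\le x^3/6\le\frac43\rho^3$. On $[2\rho,\pi/2]$ the derivative $\Lambda'(x)=1-\cos x-\sin(x-2\rho)$ is convex, with
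\[
\Lambda'(2\rho)\le2\rho^2,\qquad\Lambda'(3\rho)\le\tfrac92\rho^2-\sin\rho<0 .
\]
On $[2\rho,3\rho]$ this gives $\Lambda'(x)\le2\rho(3\rho-x)$, so $\Lambda$ increases by at most $\rho^3$. On $[3\rho,\pi/2]$, the derivative can only change sign from negative to positive, so $\Lambda$ is largest at an endpoint. Since $\Lambda(\pi/2)=\pi/2-2+\sin2\rho<0$, the claim follows.

We conclude that $\int_\tau^\infty(g-h)\le\frac76\cdot\frac73\rho^3Y\le0.46\rho^2Y$. Together with (\ref{eq:intg}), this proves the lemma.
\end{proof}

We can now bound from below the mean delay needed to sustain an oscillation of a given amplitude.

\begin{prop}\label{pr:amp}
Let $E\le1.575$. If $N\not\equiv1$ is an entire solution and $\rho=\sup|N-1|/(N+4)$, then $\rho\le1/6$ and
\[
E\ge\frac\pi2+0.07\rho^2 .
\]
\end{prop}

\begin{proof}
By Lemma \ref{l:box}, $\rho\le1/6$ and the preceding construction applies. Let $\xi=\sigma\rho$ and $z=5\xi/(2+3\xi)$. Then $N(t_1)=(1+z)/(1-z)$, so $|\log N(t_1)|\ge2|z|(1+z^2/3)$. Dividing by $Y$,
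\[
\frac{|\log N(t_1)|}Y\ge\frac{2(1+\xi)}{2+3\xi}\Bigl(1+\frac{z^2}3\Bigr)=1-\frac\xi2+\xi^2\Bigl[\frac3{2(2+3\xi)}+\frac{50(1+\xi)}{3(2+3\xi)^3}\Bigr].
\]
The bracket is decreasing on $[-1/6,1/6]$, and equals $83/45>1.84$ at $\xi=1/6$. Proposition \ref{pr:exc} and Lemma \ref{l:J} give
\[
E\ge\Bigl(1-\frac\xi2+1.84\rho^2\Bigr)+\Bigl(\frac\pi2-1+\frac\xi2-1.77\rho^2\Bigr)=\frac\pi2+0.07\rho^2 .\qedhere
\]
\end{proof}

\begin{theorem}\label{th:main}
Let $\eta$ be any distribution of delays with mean $E$.
\begin{itemize}
\item[(i)] If $E\le\pi/2$, then $\eta$ is globally stable.
\item[(ii)] If $\pi/2<E\le1.575$, then every solution of equation (\ref{eq:N}) satisfies
\[
\limsup_{t\to\infty}|N(t)-1|\le23\sqrt{E-\pi/2}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Every limit point of $N(t)$ as $t\to\infty$ is a value of an entire solution. If $E\le\pi/2$, Proposition \ref{pr:amp} shows that this entire solution is identically $1$, so $N(t)\to1$. In case (ii), it shows that the entire solution satisfies $|N-1|\le6\rho\le23\sqrt{E-\pi/2}$.

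It remains to prove stability in case (i). Suppose that it fails. Then there are $\varepsilon\in(0,1)$, solutions $N_n$ with $\delta_n=\sup_{t\le0}|N_n(t)-1|\to0$, and first times $t_n>0$ at which $|N_n(t_n)-1|=\varepsilon$. On $[0,t_n]$ we have $|\dot N_n(t)|\le2\sup_{s\le t}|N_n(s)-1|$. Gronwall's inequality gives $\varepsilon\le\delta_ne^{2t_n}$, so $t_n\to\infty$. A subsequence of $N_n(t_n+\cdot)$ therefore converges, locally uniformly on $(-\infty,0]$, to a solution $N$ with $|N-1|\le\varepsilon$ and $|N(0)-1|=\varepsilon$. By Lemma \ref{l:pers}, its forward continuation is an entire solution. This contradicts Proposition \ref{pr:amp}.
\end{proof}

When $E>\pi/2$, the Dirac mass at $E$ is not globally stable \cite{wright}. Returning to the original variables, we obtain an exact criterion for the situation in which only the mean delay is known.

\begin{cor}\label{c:main}
Let $r>0$ and $E\ge0$. The following statements about equation (\ref{eq:log}) are equivalent.
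\begin{itemize}
\item[(i)] The steady state $N^*$ is globally asymptotically stable for every distribution with mean $E$.
\item[(ii)] It is globally asymptotically stable for the discrete delay $E$.
\item[(iii)] $rE\le\pi/2$.
\end{itemize}
\end{cor}

\section{Boundary of global stability}\label{s:b}
Beyond $rE=\pi/2$, the behavior depends on the shape of the distribution. We compare Theorem \ref{th:main} with what is known for three common families.

\subsection{Discrete delays}
For a single delay, the Hopf bifurcation of equation (\ref{eq:N}) at $E=\pi/2$ is supercritical. The periodic solutions that emerge have an amplitude asymptotic to $\bigl(40(E-\pi/2)/(3\pi-2)\bigr)^{1/2}$ \cite{cmp,vdbj}. The square root in Theorem \ref{th:main}(ii) is therefore the correct order. We have not tried to optimize the factor $23$.

With several delays $\tau_i\ge0$ and weights $p_i>0$ of sum $1$, the equation
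\[
\dot N=rN\Bigl(1-\sum_{i=1}^np_iN(t-\tau_i)\Bigr)
\]
is globally stable as soon as $r\sum p_i\tau_i\le\pi/2$. Consider the three-delay example of \cite{bernard}, with delays $\tau_1$, $16\tau_1$, $96\tau_1$ and weights $0.51$, $0.39$, $0.1$. Its mean is $16.35\tau_1$, and we obtain global stability for $r\tau_1\le0.096$. The $3/2$ condition on the largest delay requires $r\tau_1\le1/64$, which is six times smaller.

\subsection{Gamma distribution}
For the gamma distribution of order $n\ge2$ and mean $E$, the characteristic equation of (\ref{eq:N}) is $\lambda+(1+\lambda E/n)^{-n}=0$. A pair of roots first enters the right half-plane at
\[
E_n=\frac{n\tan(\pi/2n)}{\cos^n(\pi/2n)}.
\]
Thus $E_2=4$, $E_3=8/3$, $E_{10}=1.79\ldots$, and $E_n\to\pi/2$. By Theorem \ref{th:main}, global stability is first lost somewhere in $[\pi/2,E_n]$. The constant $\pi/2$ is therefore optimal even within the gamma family.

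\subsection{Instantaneous feedback}
Let $\alpha\ge0$ and $\beta>0$. The equation
\[
\dot N=N\Bigl(\alpha+\beta-\alpha N-\beta\int_0^\infty N(t-\tau)\,d\eta(\tau)\Bigr)
\]
has the form (\ref{eq:log}), with $r=\alpha+\beta$ and the distribution $(\alpha\delta_0+\beta\eta)/(\alpha+\beta)$. By Corollary \ref{c:main}, it is globally stable whenever $\beta E\le\pi/2$. For $0<\alpha<\beta$, the optimal linear condition of \cite{bernard,bc} is the weaker inequality
\[
E<\frac{\arccos(-\alpha/\beta)}{\sqrt{\beta^2-\alpha^2}}.
\]
Our argument does not exploit a prescribed mass at zero delay, and it does not decide whether this inequality implies global stability for every $\eta$.

\end{document}
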